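\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cs}{\mathbin{\#}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}
\title{Complex structures on connected sums of products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of LVMB manifolds gives complex structures on certain connected sums of products of two spheres. Yau's conjecture predicts one on every even-dimensional such sum with Euler characteristic zero. In each real dimension $2n\geq 6$, we prove this for a positive proportion of the simply connected ones, described by explicit linear inequalities. We also prove it for all the simply connected ones after adding a summand whose Betti numbers are bounded in terms of $n$. As a consequence, all large enough Betti numbers which satisfy Poincar\'e duality and have alternating sum zero are those of a simply connected compact complex manifold.
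\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Calabi and Eckmann \cite{CE} show that a product of two odd-dimensional spheres is a complex manifold. Their construction is generalized by L\'opez de Medrano and Verjovsky \cite{LV}, Meersseman \cite{Me} and Bosio \cite{Bo}. The resulting LVMB manifolds are described by Battisti \cite{Ba} as quotients of toric varieties by closed complex subgroups of the torus.

A remarkable outcome of this theory is that some connected sums of products of spheres are complex \cite{Me,BM,GL}. These examples are moment-angle manifolds, of which there are finitely many in each dimension. In real dimension $6$, infinite families are given by Friedman \cite{Fr}, Lu and Tian \cite{LT}, and Grantcharov, Grantcharov and Poon \cite{GGP}. All these are cases of Yau's conjecture \cite{Ya} that a closed almost complex manifold of real dimension at least $6$ is complex. Recent progress on it concerns $S^6$ (see \cite{En}) and products with $S^4$ \cite{GTY}.

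Throughout, $n\geq3$ is fixed. We write
$$\Pi_j=S^j\times S^{2n-j}=\Pi_{2n-j}\quad(2\leq j\leq 2n-2),\qquad A_r=\Pi_r\cs\Pi_{r+1}\quad(2\leq r\leq n-1),$$
and $kM$ is the connected sum of $k$ copies of $M$. A \textbf{sum of products} is a connected sum of manifolds $\Pi_j$. It is determined by its Betti numbers $b_j$. If its Euler characteristic $\chi$ vanishes, it is parallelizable, hence almost complex. Our first result is the following.

\medskip\noindent\textbf{Theorem \ref{cone}.} \emph{Let $\Sigma$ be a sum of products with $\chi(\Sigma)=0$ and
$$b_j-b_{j-1}+\dots+(-1)^jb_0\geq 3n\qquad\text{for } 2\leq j\leq n-1.$$
Then $\Sigma$ admits a complex structure.}\medskip

These inequalities define a translate of a cone of full dimension in the hyperplane $\chi=0$. So they hold for a positive proportion of the sums with $\chi=0$, counted by number of summands. In particular, every sum of products is a connected summand of a complex one. We also obtain highly connected examples.

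\medskip\noindent\textbf{Theorem \ref{hyper}.} \emph{Let $2\leq r\leq n-1$ and $k\geq0$, with $k$ even if $r$ is odd. For every odd $a$ with $r<a<2r$, the manifold $\Pi_a\cs kA_r$ admits a complex structure.}\medskip

For $n$ odd, this covers all $(n-2)$-connected sums of products with $\chi=0$. For an arbitrary sum with $\chi=0$, the conjecture holds up to a summand of bounded size.

\medskip\noindent\textbf{Theorem \ref{bounded}.} \emph{There is a constant $C(n)$ with the following property. For every sum of products $\Sigma$ with $\chi(\Sigma)=0$, there is a closed simply connected manifold $X'$, with total Betti number at most $C(n)$, such that $X'\cs\Sigma$ admits a complex structure.}\medskip

This gives an asymptotic answer, when $\chi=0$, to the question of which Betti numbers occur for compact complex manifolds (see the survey \cite{St}).

\medskip\noindent\textbf{Corollary \ref{betti}.} \emph{There is a constant $C'(n)$ with the following property. Let $b_0,\dots,b_{2n}$ be integers with $b_0=1$, $b_1=0$, $b_j=b_{2n-j}$, $\sum(-1)^jb_j=0$, and $b_j\geq C'(n)$ for $2\leq j\leq n$. Then they are the Betti numbers of a simply connected compact complex manifold of dimension $n$.}\medskip

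We do not prove that every sum of products with $\chi=0$ is complex, and we say nothing about the case $\chi\neq0$.

Several tools are borrowed. The quotient construction is that of \cite{LV,Me}, in the toric language of \cite{Ba}, and we apply it to hypersurfaces. The use of Brieskorn links to produce non-K\"ahler manifolds goes back to Brieskorn and Van de Ven \cite{BV}. Wall-crossing is treated as a surgery in \cite{BM}. Recognizing a connected sum as the boundary of a product with a disc is the method of \cite{GL}. The main new ingredient is a holomorphic surgery along one elliptic curve (theorem \ref{surgery}). It adds arbitrarily many copies of a chosen $A_r$, and only four other summands.

The first section contains preliminary facts. In the second we prove theorem \ref{hyper}. The third is devoted to the surgery, and the fourth to theorem \ref{cone}. In the fifth we prove theorem \ref{bounded} and its corollary.

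\section{Toric quotients and handlebodies}

\subsection{The quotient construction}

Let $T=(\C^*)^m$ act on $\C^N$ with weights $a_1,\dots,a_N\in\Z^m$. Let $T_c$ be its compact torus, and set $\mu(z)=\sum|z_j|^2a_j$. A vector $\eta\in\R^m$ is \textbf{generic} if it lies in no cone spanned by fewer than $m$ weights. Let $\Omega_\eta$ be the open set of points $z$ such that $\eta$ lies in the cone spanned by $\{a_j\mid z_j\neq0\}$.

\begin{Lem}\label{quotient}
Let $\eta$ be generic, and let $H\subset T$ be a closed complex subgroup mapping isomorphically onto $T/T_c\cong\R^m$. For every closed $T$-invariant complex submanifold $Y\subset\Omega_\eta$, the quotient $Y/H$ is a complex manifold. It is $T_c$-equivariantly diffeomorphic to $Y\cap\mu^{-1}(\eta)$.
\end{Lem}

\begin{proof}
For $z\in\Omega_\eta$, the vector $\eta$ is interior to the above cone. So the function
$$\xi\longmapsto\sum e^{2\langle a_j,\xi\rangle}|z_j|^2-2\langle\eta,\xi\rangle$$
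on $\R^m$ is proper and bounded below, with positive definite Hessian. It has a unique critical point. Hence the orbit of $z$ under $(\R_{>0})^m$ meets $\mu^{-1}(\eta)$ once, transversally. Since $\mu$ is $T_c$-invariant, the action map $H\times\mu^{-1}(\eta)\to\Omega_\eta$ is a diffeomorphism.
\end{proof}

For $m=2$ we use $H=\{(e^{2\pi it},e^{2\pi i\tau t})\mid t\in\C\}$ with $\tau\notin\R$. Then $T/H\cong T_c$ is an elliptic curve. Every elliptic curve, with any basis of its fundamental group, arises in this way.

\subsection{Recognizing sums of products}

Corners are smoothed without mention, and $\natural$ denotes the boundary connected sum. We shall often use two facts.
\begin{itemize}
\item[-] By general position, a null-homotopic closed submanifold of dimension $j$, in a connected manifold of dimension at least $2j+2$, lies in a ball. If it is a sphere, it is unknotted.
\item[-] If $S^1\times S^1$ acts on a simply connected space, then its orbit maps are null-homotopic. Indeed they extend equivariantly to $D^2\times S^1$.
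\end{itemize}

The next lemma is a standard consequence of Smale's work \cite{Sm}.

\begin{Lem}\label{smale}
Let $W$ be a compact stably parallelizable $(2n+1)$-manifold with simply connected boundary. If $W\simeq\bigvee_iS^{j_i}$ with $2\leq j_i\leq n$, then $\partial W$ is diffeomorphic to the connected sum of the $\Pi_{j_i}$.
\end{Lem}

\begin{proof}
The spheres embed disjointly in the interior of $W$. Their normal bundles are stably trivial of rank greater than $j_i$, hence trivial. Joining tubular neighbourhoods by tubes, we get a submanifold $\natural_i(S^{j_i}\times D^{2n+1-j_i})$ whose inclusion is a homotopy equivalence. Its complement is a simply connected $h$-cobordism.
\end{proof}

\begin{Lem}\label{spun}
Let $2\leq r\leq n-1$ and $e=n-r$. Let $N$ be a closed, $(r-1)$-connected, stably parallelizable $(2r+1)$-manifold with $H_r(N)\cong\Z^k$. Let $P$ be the complement of an open tubular neighbourhood of an embedded sphere $S^{2p-1}$, with $1\leq p\leq r/2$. Then $P$ is simply connected, it has a spine of dimension at most $2r-1$, and
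$$\partial(P\times D^{2e})\cong\Pi_{2r+1-2p}\cs kA_r.$$
\end{Lem}

\begin{proof}
As $2p-1\leq r-1$, the sphere is null-homotopic and unknotted. So $P\cong N^\circ\,\natural\,(S^{2r+1-2p}\times D^{2p})$, where $N^\circ$ is $N$ minus an open ball. By Poincar\'e duality, $N^\circ$ is homotopy equivalent to a wedge of $k$ spheres $S^r$ and $k$ spheres $S^{r+1}$. By \cite{Sm} it has a handle decomposition with the corresponding handles. Now apply lemma \ref{smale} to $N^\circ\times D^{2e}$.
\end{proof}

\section{Hypersurfaces in weighted Calabi--Eckmann manifolds}

\subsection{A family of links}

\begin{Def}
A pair of integers $(r,k)$ is \textbf{admissible} if $2\leq r\leq n-1$, $k\geq0$, and $k$ is even when $r$ is odd.
\end{Def}

Fix such a pair and an integer $p$ with $1\leq p\leq r/2$. For $s\in\C^{r+2-2p}$, set
$$f(s)=\begin{cases}s_1^{k+1}-s_2^{k+1}+\sum_{j\geq3}s_j^2&\text{if $r$ is even},\\[2pt] s_1^2+s_2^{k+1}+s_3^{2k+2}+\sum_{j\geq4}s_j^2&\text{if $r$ is odd}.\end{cases}$$
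This polynomial is weighted homogeneous of degree $\delta=4k+4$, and the weights $w_j$ of the variables $s_j$ are even. The hypersurface
$$V=\{(u,s,y)\in\C^p\times\C^{r+2-2p}\times\C^p\mid u_1y_1+\dots+u_py_p=f(s)\}$$
has dimension $r+1$ and is smooth away from the origin.

\begin{Lem}\label{link}
The link $N$ of $V$ is $(r-1)$-connected and stably parallelizable, and $H_r(N)\cong\Z^k$.
\end{Lem}

\begin{proof}
For $k=0$ the link is a sphere. In general, the first two properties are in \cite{Mi1}, and $H_r(N)$ is the cokernel of $h-1$, where $h$ is the monodromy. By Pham's formula \cite[\S9]{Mi1}, adding two squares to a Brieskorn polynomial does not change $h$. So we may keep only the first two variables $s_j$ if $r$ is even, and the first three if $r$ is odd.

In the first case we get a link with $k+1$ components in $S^3$, and the Wang sequence shows that the cokernel is $\Z^k$. In the second case the cokernel is the first homology group of the Brieskorn manifold $M(2,k+1,2k+2)$. This manifold is a circle bundle of Euler number $-1$ over a surface of genus $k/2$ \cite[theorem 7.3]{Mi2}, so we get $\Z^k$ again.
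\end{proof}

\subsection{The torus action}

We add a vector of variables $z$, and one variable $v$ which is only used in section \ref{sec3}. Let $T=(\C^*)^2$ act with the weights
\begin{equation}\label{weights}
\begin{array}{c|c|c|c|c}u_i&s_j&y_i&z_i&v\\\hline(1,0)&(-w_j,-w_j)&(-\delta-1,-\delta)&(-4,-2)&(0,1)\end{array}
\end{equation}
This action preserves $V$. Put $\sigma=\sum w_j|s_j|^2$, and replace the components of $\mu$ by
\begin{align*}
\rho&=\mu_1-2\mu_2=|u|^2+\sigma+(\delta-1)|y|^2-2|v|^2,\\
\theta&=-\mu_2=\sigma+\delta|y|^2+2|z|^2-|v|^2.
\end{align*}
We have
\begin{align}
\theta-\rho&=-|u|^2+|y|^2+2|z|^2+|v|^2,\label{saddle}\\
\delta\rho-(\delta-1)\theta&=\delta|u|^2+\sigma-2(\delta-1)|z|^2-(\delta+1)|v|^2.\label{top}
\end{align}
The line $\rho=1$ meets the rays of the weights at $\theta=0$, $1$ and $\delta/(\delta-1)$. Choose $\theta_1$ slightly smaller than $\delta/(\delta-1)$, and let $\eta_1$ be the generic vector given by $\rho=1$, $\theta=\theta_1$. By \eqref{top}, we have $(u,s)\neq0$ wherever $\rho=1$ and $\theta\leq\theta_1$.

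Identify $N$ with $V\cap\{\rho=1\}$ and set $P=N\cap\{\theta\leq\theta_1\}$. Again by \eqref{top}, the set $N\setminus P$ is defined by $\delta|u|^2+\sigma<\varepsilon$ with $\varepsilon$ small. It is a tubular neighbourhood of the sphere $N\cap\{u=s=0\}\cong S^{2p-1}$. So lemma \ref{spun} applies to $P$.

\begin{The}\label{hyper}
Let $(r,k)$ be admissible. For every odd $a$ with $r<a<2r$, the manifold $\Pi_a\cs kA_r$ admits a complex structure.
\end{The}

\begin{proof}
Write $a=2r+1-2p$, so that $1\leq p\leq r/2$. Take $z\in\C^e$ with $e=n-r$, and omit $v$. The variety $(V\times\C^e)\cap\Omega_{\eta_1}$ is smooth. By lemma \ref{quotient}, its quotient by $H$ is a complex manifold diffeomorphic to
$$\{(x,z)\in N\times\C^e\mid\theta(x)+2|z|^2=\theta_1\}\cong\partial(P\times D^{2e}).$$
Lemmas \ref{spun} and \ref{link} give the result.
\end{proof}

\section{A surgery along an elliptic curve}\label{sec3}

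In order to combine different values of $r$, we now make the previous construction local. Let $\B$ be the closed unit ball of $\C^{n-1}$.

\begin{Def}
A \textbf{tube} in a complex $n$-fold $X$ is a holomorphic embedding of a neighbourhood of $E\times\B\subset E\times\C^{n-1}$, where $E$ is an elliptic curve, such that $E\times\{0\}$ is null-homotopic in $X$.
\end{Def}

A spin structure on $E\times\B$ defines a homomorphism $\pi_1(E)\to\Z/2$. It vanishes on a circle subgroup exactly when the action of this circle lifts to the spin bundle. The homomorphism determines the spin structure. If $X$ is spin, we call a tube \textbf{odd} when its homomorphism is non-zero.

\begin{The}\label{surgery}
Let $X$ be a compact connected complex $n$-fold with a tube, and let $(r,k)$ be admissible. There is a compact complex manifold $\widehat X$, containing $X\setminus(E\times\{0\})$ as an open subset, such that
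$$\widehat X\cong X\cs Q\cs\Pi_{2r-1}\cs kA_r.$$
Here $Q$ is simply connected and has the Betti numbers of $2\Pi_2\cs\Pi_3$. If $X$ is spin and the tube is odd, we can arrange that the spin structure extends to $\widehat X$ and that $Q\cong2\Pi_2\cs\Pi_3$.
\end{The}

A tube contains arbitrarily many disjoint smaller tubes. By general position, each of them remains null-homotopic after removing the cores of the others. So the theorem can be applied repeatedly, and odd tubes remain odd.

\subsection{The complex manifold}

Take $p=1$, $e=n-r$ and $z\in\C^{e-1}$. Consider
$$Y=V\times\C^{e-1}\times\C=\{(u,s,y,z,v)\mid uy=f(s)\},$$
with the action \eqref{weights}, and the $T$-invariant map
$$\pi:Y\to\C^{n-1},\qquad\pi=\big((uv)^{w_1}s_1,\dots,(uv)^{w_r}s_r,\ u^4v^2z\big).$$
Since $y=f(s)/u$ where $u\neq0$, we have an equivariant isomorphism
\begin{equation}\label{chart}
(u,v,\pi):Y\cap\{uv\neq0\}\longrightarrow T\times\C^{n-1}.
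\end{equation}

\begin{Lem}\label{proper}
The map $(\pi,\mu):Y\to\C^{n-1}\times\R^2$ is proper.
\end{Lem}

\begin{proof}
Suppose that a sequence tends to infinity while $\pi$ and $\mu$ stay bounded. We have
$$\mu_1=|u|^2-\sigma-(\delta+1)|y|^2-4|z|^2,\qquad\mu_2=|v|^2-\sigma-\delta|y|^2-2|z|^2.$$
So $|u|$, $|v|$ and $|(s,y,z)|$ all tend to infinity. As $\pi$ is bounded, $s$ and $z$ tend to $0$, and so does $y=f(s)/u$. This is a contradiction.
\end{proof}

Write $E=T/H$. By lemmas \ref{quotient} and \ref{proper}, the quotient $(Y\cap\Omega_{\eta_1})/H$ is a complex $n$-fold, proper over $\C^{n-1}$. Call $U_1$ the preimage of $\B$ in it.

At a point where $\pi\neq0$, the coordinates $u$, $v$ and $(s,z)$ are non-zero. The weights of its non-zero coordinates then span $\R^2$ positively, so the point lies in $\Omega_{\eta_1}$. By \eqref{chart}, the part of $U_1$ over $\B\setminus\{0\}$ is biholomorphic to $E\times(\B\setminus\{0\})$. We obtain $\widehat X$ by gluing $U_1$ to $X\setminus(E\times\{0\})$ along this set. It is a compact complex manifold.

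\subsection{The trace of the surgery}

Set
$$G=Y\cap\{\rho=1,\ -1\leq\theta\leq\theta_1,\ |\pi|\leq1\}.$$
This set is compact and $T_c$-invariant. It lies in the smooth part of $Y$, since $(u,s)\neq0$ on it. At any of its points, the image of $d(\mu|_Y)$ contains the weights of the non-zero coordinates, as one sees by differentiating along the $T$-orbit. In particular it contains the vector $\mu$, so $1$ is a regular value of $\rho$.

Let $I=[-1,\theta_1]$, and let $[u,v]$ be the class of $(u,v)$ in $E$. Where $\pi\neq0$, the argument of lemma \ref{quotient} applies to every value of $\mu$. Hence $([u,v],\pi,\theta)$ identifies $G\cap\{\pi\neq0\}$ with $E\times(\B\setminus\{0\})\times I$. On $U_0=G\cap\{\theta=-1\}$ we have $\mu=(3,1)$, so $uv\neq0$, and $([u,v],\pi)$ identifies $U_0$ with $E\times\B$. Thus $G$ is a cobordism of dimension $2n+1$ from $E\times\B$ to $U_1$, which is a product along the boundary.

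The manifold $P$ of the previous section is $G\cap\{z=0,\ v=0\}$. The coordinates $(z,v)\in\C^e$ trivialize its normal bundle.

\begin{Lem}\label{trace}
We have $\partial G\cong\Pi_{2r-1}\cs kA_r$.
\end{Lem}

\begin{proof}
At a critical point of $\theta|_G$, the weights of the non-zero coordinates are collinear. So either $u$ or $s$ is the only non-zero group of coordinates. This gives two critical sets, both contained in $P$.
\begin{itemize}
\item[-] The circle $C=\{|u|=1,\ s=y=z=v=0\}$ lies at level $0$. Normal coordinates are $(s,z,v)$. The formula defining $\theta$ shows that $C$ is a non-degenerate critical manifold, with negative coordinate $v$.
\item[-] The manifold $L=\{f(s)=0,\ \sigma=1,\ u=y=z=v=0\}$ lies at level $1$. Normal coordinates are $(u,y,z,v)$, because $df\neq0$ on $L$. By \eqref{saddle}, it is non-degenerate, with negative coordinate $u$.
\end{itemize}

Up to homotopy, $G\cap\{\theta\leq1/2\}$ is obtained from $U_0$ by attaching the negative disc bundle over $C$. We do this $T_c$-equivariantly. The boundary of the disc bundle is a single free orbit, so the attaching map to $U_0\cong E\times\B$ is a homotopy equivalence. Hence the inclusion of $C$ in $G\cap\{\theta\leq1/2\}$ is a homotopy equivalence.

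The function $\theta|_P$ has its minimum along $C$. Its only other critical set is $L$, with the same negative bundle as in $G$. It follows that $P\to G$ is a homotopy equivalence. In particular $G$ is simply connected.

The positive bundles of $C$ and $L$ have real ranks $2n-2$ and $2e+2$, both at least $4$. So $U_1$ is simply connected. By van Kampen's theorem, so is $\partial G\cong U_0\cup U_1$.

Now push $P$ into the interior of $G$ and take a tubular neighbourhood $P\times D^{2e}$. It has a spine of codimension at least $4$, so its complement is simply connected. By excision, this complement is an $h$-cobordism. Therefore $\partial G\cong\partial(P\times D^{2e})$, and lemma \ref{spun} applies with $p=1$.
\end{proof}

\subsection{Proof of theorem \ref{surgery}}

The manifold $\widehat X$ is obtained by removing $E\times\B$ from both $X$ and $\partial G$, and gluing the remainders. The torus $E\times\{0\}$ is null-homotopic in $X$ by assumption, and in $\partial G$ because it is an orbit. Since $2n\geq6$, each copy of $E\times\B$ lies in a ball. Therefore
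$$\widehat X\cong X\cs\partial G\cs Q,\qquad Q=\partial W,$$
where $W$ is the union of two $(2n+1)$-balls along a copy of $E\times\B$ in their boundaries.

The manifold $Q$ is simply connected by van Kampen's theorem. The space $W$ has the homotopy type of the suspension of $E$, which is $S^2\vee S^2\vee S^3$. The exact sequence of $(W,Q)$ and Lefschetz duality give the Betti numbers of $Q$. With lemma \ref{trace}, this proves the first assertion.

The manifold $G$ is stably parallelizable, hence spin. The second circle of $T_c$ fixes $C$ pointwise. Its weights on the normal coordinates $s_j$, $z_i$ and $v$ are $-w_j$, $-2$ and $1$. Their sum is odd, so this action does not lift to the spin bundle. Thus the homomorphism $\pi_1(T_c)\to\Z/2$ defined by $U_0$ is non-zero.

Assume that $X$ is spin and that the tube is odd. The group $\operatorname{SL}_2(\Z)$ is transitive on the non-zero homomorphisms $\Z^2\to\Z/2$. So we can choose the identification $E=T/H$ in such a way that the two spin structures on $E\times\B$ agree. Then $(X\times[0,1])\cup G$ is spin, and so are $\widehat X$ and its summand $Q$.

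As $H^2(W,Q;\Z/2)=0$, the manifold $W$ is spin too. Since $W\simeq S^2\vee S^2\vee S^3$, it is stably parallelizable. Lemma \ref{smale} gives $Q\cong2\Pi_2\cs\Pi_3$.\qed

\section{Which sums of products are complex?}

\begin{The}\label{cone}
Let $\Sigma$ be a sum of products with $\chi(\Sigma)=0$, and set $q_j=b_j-b_{j-1}+\dots+(-1)^jb_0$. If $q_j\geq3n$ for $2\leq j\leq n-1$, then $\Sigma$ admits a complex structure.
\end{The}

We need a manifold from which to start, and a count of what repeated surgeries produce.

\begin{Lem}\label{seed}
The manifold $\Pi_3$ has a complex structure with an odd tube. If $n$ is even, so does $\Pi_3\cs(n+1)A_{n-1}$.
\end{Lem}

\begin{proof}
In the first case let $N=S^{2n-1}$. In the second case, choose $\lambda_0,\dots,\lambda_n\in\Z^2\subset\C$ with arguments close to $2\pi j/(n+1)$, and let
$$N=\Big\{x\in S^{2n+1}\ \Big|\ \sum|x_j|^2\lambda_j=0\Big\}.$$
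By L\'opez de Medrano's theorem (see \cite{LV,GL}), this is the connected sum of $n+1$ copies of $S^{n-1}\times S^n$.

Lemma \ref{quotient} makes $N\times S^1$ a complex manifold. In the first case, use $n$ weights $(1,0)$, one weight $(0,1)$, and $\eta=(1,1)$. In the second, use the weights $(\lambda_j,1,0)$ and $(0,0,0,1)$, the vector $\eta=(0,0,1,1)$ and the group $H\times H$. In both cases, the scalar action on $N$ and the rotations of $S^1$ form a free holomorphic action of an elliptic curve $E$. An orbit $\gamma\times S^1$ has a neighbourhood $E\times\B$. Smoothly, we may write it as $(\gamma\times\B)\times S^1$, with $\gamma\times\B\subset N$.

Choose positive integers $m_1,\dots,m_{n-1}$ with even sum. Let $T$ act on
$$\{(u,z,v)\in\C^*\times(\C^{n-1}\setminus\{0\})\times\C\}$$
with weights $(1,0)$, $(-1,-m_i)$ and $(0,1)$. The quotient by $H$ is a complex manifold, identified with the slice $\{|u|=|z|=1\}$. The invariant map $(uv^{m_i}z_i)_i$ sends it properly to $\C^{n-1}$. Over $\C^{n-1}\setminus\{0\}$ it is a product with $E$, as in \eqref{chart}. So we can replace $E\times\B$ holomorphically by the preimage of $\B$, which is $S^1\times S^{2n-3}\times D^2$. The gluing map is
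$$(u,z,v)\longmapsto\big(u,(uv^{m_i}z_i)_i,v\big)\in\gamma\times\partial\B\times S^1.$$
The loop $v\mapsto\operatorname{diag}(v^{m_i})$ is null-homotopic in $\operatorname{SO}(2n-2)$. So this map extends to a diffeomorphism of $S^1\times S^{2n-3}\times D^2$. The new complex manifold is therefore $\partial(P\times D^2)$, where $P$ is $N$ minus the interior of $\gamma\times\B$. Lemma \ref{spun}, with $r=n-1$ and $p=1$, identifies it as claimed.

An orbit $\gamma'\times S^1\subset P\times S^1$ is null-homotopic, since $P$ and $\partial(P\times D^2)$ are simply connected. So it is the core of a tube. The rotation of $S^1$ extends smoothly to $\partial(P\times D^2)$, with a fixed set of codimension $2$ and normal weight $1$. Hence the tube is odd.
\end{proof}

We now write connected sums additively, in the free abelian group on $\Pi_2,\dots,\Pi_n$. The elements $\sum c_j\Pi_j$ with $\sum(-1)^jc_j=0$ form a subgroup with basis $A_2,\dots,A_{n-1}$. A surgery along an odd tube adds $J_r+kA_r$, where $J_r=2\Pi_2+\Pi_3+\Pi_{2r-1}$.

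\begin{Lem}\label{count}
Let $m_2\geq3n-7$ and $m_j\geq3n/2$ for $3\leq j\leq n-1$ be integers, with $m_{n-1}$ even if $n$ is even. Then $\sum m_jA_j$ is a sum of elements $J_r+kA_r$ with $(r,k)$ admissible.
\end{Lem}

\begin{proof}
Put $o=\min(2r-1,\,2n-2r+1)$, an odd integer between $3$ and $n$. Then
$$J_r=2A_2+\sum_{j=3}^{o-1}(-1)^jA_j.$$
Subtract $J_2+\dots+J_{n-1}$ from $\sum m_jA_j$. Next, go through the odd integers $j$ with $3\leq j\leq n-2$, in decreasing order. If the coefficient of $A_j$ is odd, subtract one more $J_r$, with $2r-1=j+2$. This makes that coefficient even, and does not affect the larger odd indices. If $n$ is even, no $J_r$ involves $A_{n-1}$.

We have subtracted at most $(n-2)+(n-3)/2=(3n-7)/2$ terms. So the remainder $\sum k_rA_r$ has $k_r\geq0$, and $k_r$ is even for odd $r$. We use the pairs $(r,k_r)$, together with one pair $(r,0)$ for each additional term.
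\end{proof}

\begin{proof}[Proof of theorem \ref{cone}]
Comparing Betti numbers and using $\chi(\Sigma)=0$, we find
$$\Sigma=\Pi_3+(q_2-1)A_2+q_3A_3+\dots+q_{n-1}A_{n-1}.$$
Let $X=\Pi_3\cs(n+1)A_{n-1}$ if $n$ is even and $q_{n-1}$ is odd, and let $X=\Pi_3$ otherwise. Then $\Sigma-X$ satisfies the hypotheses of lemma \ref{count}. Give $X$ the complex structure of lemma \ref{seed}, and apply theorem \ref{surgery} once for each term, along disjoint odd tubes.
\end{proof}

\section{Arbitrary sums with vanishing Euler characteristic}

Let $b(M)$ be the sum of the rational Betti numbers of $M$. In this section, $O(1)$ denotes a quantity bounded in terms of $n$.

\begin{The}\label{bounded}
There is a constant $C(n)$ with the following property. For every sum of products $\Sigma$ with $\chi(\Sigma)=0$, there is a closed simply connected manifold $X'$, with $b(X')\leq C(n)$, such that $X'\cs\Sigma$ admits a complex structure. This complex manifold has Euler characteristic zero and contains a tube.
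\end{The}

We have to produce pairs of summands whose degrees are not adjacent. Call $(r,\ell)$ a \textbf{type} if $r\geq2$, $\ell\geq2$ and $r+2\ell-1\leq n$. For a type, set $c=n+1-r-\ell$, so that $c\geq\ell$. Types exist only for $n\geq5$, which we assume until section \ref{end}.

\subsection{An elliptic bundle}

For each type, blow up a point of $\PP^{n-2}$, using distinct points. Then blow up a linear subspace $\PP^{r-2}$ of the exceptional divisor. The second exceptional divisor is the projective bundle
$$\Delta_{r,\ell}=\PP\big(\OO(1)^{n-r-1}\oplus\OO(-1)\big)\longrightarrow\PP^{r-2}.$$
Since $n-r-1\geq\ell$, it contains $\PP(\OO(1)^\ell)=\PP^{r-2}\times\PP^{\ell-1}$.

Let $B_0$ be the product of $\PP^1$ with this blown-up space. Let $L_1$ and $L_2$ be the pull-backs to $B_0$ of $\OO(-\sum\Delta_{r,\ell})$ and $\OO_{\PP^{n-2}}(1)$. They define a principal $T$-bundle. Its quotient $X_0$ by $H$ is a principal elliptic bundle of dimension $n$. Smoothly, $X_0$ is the fibre product of the two circle bundles.

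For each type, $B_0$ contains the submanifold
$$Z=S\times\PP^{\ell-1},\qquad S=\PP^1\times\PP^{r-2},$$
of codimension $c$. These submanifolds are disjoint. The bundle $L_2$ is trivial near $Z$, and $L_1$ has degree $1$ on $\PP^{\ell-1}$.

Choose a smooth divisor $\Gamma\subset S$ of bidegree $(k,5)$, where $k\geq5$ depends on the type. For $r=2$ this means $k$ points. For even $r\geq4$, we take $\Gamma$ close to the divisor with affine equation
\begin{equation}\label{quintic}
x_1^5+x_2^5+x_3^5+x_4^2+\dots+x_{r-1}^2=0.
\end{equation}
A general $\Gamma$ is a family of quintics over $\PP^1$ with $k(r-1)4^{r-2}$ nodal fibres. Computing its Euler characteristic and using the Lefschetz theorem, we get
\begin{equation}\label{growth}
b(\Gamma)=b_{r-2}(\Gamma)+O(1)=k(r-1)4^{r-2}+O(1).
\end{equation}

Blow up $B_0$ along all the submanifolds $\Gamma\times\PP^{\ell-1}$, and let $\Delta$ be the total exceptional divisor. Let $X_1$ be the principal elliptic bundle defined by $L_1$ and $L_2\otimes\OO(\Delta)$. These line bundles have degrees $(1,0)$ on a general line in a fibre of $\Delta_{r,\ell}$, and $(0,1)$ on a general line of $\PP^{n-2}$. So $X_1$ is simply connected. Consequently its fibres are cores of tubes.

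\subsection{Splitting off the summands}

We first describe $X_1$ by surgery on $X_0$. Fix a type, and let $\widetilde Z$ be the circle bundle of $L_1$ over $Z$. A tubular neighbourhood of $\widetilde Z$ in the circle bundle of $L_1$ is a fibre bundle $\mathcal D\to S$. Its fibre is $S^{2\ell-1}\times D^{2c}$, because a complex vector bundle of rank $c\geq\ell$ on $S^{2\ell-1}$ is trivial. The manifold $X_0$ contains $\mathcal D\times S^1$.

Let $\widetilde\Gamma\subset\widetilde Z$ be the preimage of $\Gamma$, and let $\nu$ be its normal bundle in $\mathcal D$. Write $D(\nu)$ and $S(\nu)$ for the disc and sphere bundles. Over the blow-up of $D(\nu)$, the circle bundle of $\OO(\Delta)$ is $S(\nu)\times D^2$. So $X_1$ is obtained from $X_0$ by replacing $D(\nu)\times S^1$ with $S(\nu)\times D^2$, where the first set is parametrized by $(w,t)\mapsto(tw,t^{-1})$.

Perform the same surgery on $S\times S^1$, using the normal bundle $\nu_\Gamma$ of $\Gamma$ in $S$. Its trace
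$$M=(S\times S^1\times[0,1])\cup(D(\nu_\Gamma)\times D^2)$$
is a simply connected $2r$-manifold. Its boundary consists of $S\times S^1$ and a second circle bundle $\partial_+M$ over $S$. The projection to $S$ extends to $M$ by $(w,t)\mapsto tw$. Let $R\to M$ be the pull-back of $\mathcal D$. The bundle $\nu$ is the sum of $\nu_\Gamma$ and the normal bundle of $\widetilde Z$. Hence the trace $W$ of the surgery from $X_0$ to $X_1$ is the union of $X_0\times[0,1]$ and of the pieces $R$, one for each type, attached along $\mathcal D\times S^1$.

There is a second description of $M$. If $g$ is an equation of $\Gamma$, consider the smooth hypersurface $\{tw=g\}$ in the total space of $\OO\oplus\OO(\Gamma)$ over $S$. On it, $|w|^2-|t|^2$ is a proper Morse--Bott function with critical set $\Gamma$, and $M$ is the preimage of $[-1,1]$. In particular, $TM$ is stably the pull-back of $TS$.

\begin{Lem}\label{middle}
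Let $r\geq3$. The interior of $M$ contains a compact stably parallelizable submanifold $F$ of codimension $0$ such that:
\begin{itemize}
\item[-] $F$ is homotopy equivalent to a wedge of $b(\Gamma)+O(1)$ spheres $S^r$,
\item[-] $\partial F$ is a homotopy sphere,
\item[-] the map $F\to S$ is null-homotopic.
\end{itemize}
\end{Lem}

\begin{proof}
Up to homotopy, $M\to S$ is the inclusion of $(S\times S^1)\cup(\Gamma\times D^2)$ in $S\times D^2$. So $H_j(S,M)\cong H_{j-2}(S,\Gamma)$, which vanishes for $j\leq r$ by the Lefschetz theorem. Let $K$ be the kernel of $H_r(M)\to H_r(S)$, modulo torsion. Its rank is $b(\Gamma)+O(1)$. By the relative Hurewicz theorem, its elements are represented by spheres which are null-homotopic in $S$. On these spheres $TM$ is stably trivial.

We claim that $K$, with the intersection form, contains a unimodular sublattice of corank $O(1)$. The cokernel of $H_r(M)\to H_r(M,\partial M)$ embeds in $H_{r-1}(\partial M)$, so it has $O(1)$ generators. Moreover $K$ is a direct summand of corank $O(1)$ in $H_r(M)$ modulo torsion. Hence the cokernel of $K\to K^*$ has $O(1)$ generators. Thus the radical of $K$ has rank $O(1)$, and a complement $K'$ of the radical has a discriminant group with $l=O(1)$ generators.

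If $r$ is odd, the claim follows from the normal form of alternating forms over $\Z$.

If $r$ is even, $K'$ is an even lattice, because the spheres have stably trivial normal bundles. By \eqref{quintic}, the hypersurface $M$ contains the Milnor fibre of $x_1^5+x_2^5+x_3^5$ plus an even number of squares. Up to sign, its intersection form is that of the affine Fermat quintic surface, which is indefinite. So $K'$ is indefinite.

We now use a result of Nikulin \cite[corollary 1.13.5]{Ni}. Consider an even lattice of signature $(t_+,t_-)$ whose discriminant group has $l$ generators. If $t_+\geq1$, $t_-\geq8$ and $t_++t_-\geq9+l$, then it has the negative definite lattice $E_8$ as an orthogonal summand. Apply this to $\pm K'$ repeatedly, as long as $\max(t_+,t_-)\geq9+l$. The remainder stays indefinite, and at the end its rank is at most $16+2l$. This proves the claim.

Represent a basis of the unimodular sublattice by a map $\bigvee S^r\to M$ which is null-homotopic in $S$. Wall's embedding theorem \cite{Wa} applies to a $(2i-m+1)$-connected map from a finite $i$-complex to an $m$-manifold with $i\leq m-3$. It deforms such a map into a homotopy equivalence onto a compact submanifold $F$ of codimension $0$, with $\pi_1(\partial F)\cong\pi_1(F)$. Here $i=r$ and $m=2r$, and our map is $1$-connected. The intersection form of $F$ is unimodular, so $\partial F$ is a homotopy sphere.
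\end{proof}

\begin{Lem}\label{split}
The manifold $X_1$ is the connected sum of a manifold $X''$ with $b(X'')=O(1)$ and, for each type, of $b(\Gamma)+O(1)$ copies of $\Pi_r\cs\Pi_{r+2\ell-1}$.
\end{Lem}

\begin{proof}
Let $r\geq3$. Join $F$ to $\partial_+M$ by a thickened arc. The complement of an open disc in $\partial F$ is a disc, since $2r-1\geq5$. So we get a decomposition $M=M'\,\natural\,F$, with $S\times S^1\subset\partial M'$. The bundle $R$ is trivial over $F$. Put $\Phi=F\times D^{2c}$.

If $r=2$, the bundle $\mathcal D\to\PP^1$ is trivial, so $R=M\times D^{2c}\times S^{2\ell-1}$. Here $M$ is spin, and it is built from $S\times S^1$ with $k$ handles of index $2$. Multiply by $D^{2c}$. After the first handle, the other attaching circles are null-homotopic, so they form a trivial link in a ball. Hence $M\times D^{2c}$ has a boundary summand $\Phi$, made of $k-1$ copies of $S^2\times D^{2c+2}$.

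In both cases $W$ is obtained from a smaller cobordism $W'$, from $X_0$ to some manifold $X''$, by attaching the pieces $\Phi\times S^{2\ell-1}$. Each piece is attached along $D\times S^{2\ell-1}\subset X''$, where $D$ is a disc in $\partial\Phi$.

The core sphere of $D\times S^{2\ell-1}$ is null-homotopic in $X''$. Indeed, push it to a section of $S^{2\ell-1}\times\partial D^{2c}$, which we may choose freely, and transport it along a path in $M$ to $\partial\mathcal D\times S^1\subset X_0$. The corresponding $\PP^{\ell-1}$ lies in a subspace $\PP^\ell$ of a fibre of $\Delta_{r,\ell}$. Over $\PP^\ell$, the circle bundle of $L_1$ is a sphere $S^{2\ell+1}$, which meets $\widetilde Z$ along $S^{2\ell-1}$. Choose the section pointing into a hemisphere $D^{2\ell}\subset S^{2\ell+1}$ bounded by $S^{2\ell-1}$. The rest of this hemisphere is a null-homotopy outside the modified regions.

Since $2\ell-1\leq n-2$, the attaching regions lie in disjoint balls. So $X_1$ is the connected sum of $X''$ and of the boundaries of the manifolds
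$$W_\Phi=D^{2n+1}\cup_{D\times S^{2\ell-1}}(\Phi\times S^{2\ell-1})\simeq\bigvee\big(S^r\vee S^{r+2\ell-1}\big).$$
These boundaries are simply connected, being summands of $X_1$. The manifold $\Phi\times S^{2\ell-1}$ is stably parallelizable and retracts onto $D\times S^{2\ell-1}$. So the stable framing of the ball extends over $W_\Phi$. Lemma \ref{smale} now gives the stated summands.

Finally, by the Thom isomorphism, $H_*(W,X_0)$ and $H_*(W,X_1)$ both have total rank $\sum b(\widetilde\Gamma)\leq2\sum b(\Gamma)$, where the sums run over the types. Hence $b(X_1)\leq b(X_0)+4\sum b(\Gamma)$. The summands account for $4\sum b(\Gamma)+O(1)$ of this, so $b(X'')=O(1)$.
\end{proof}

\subsection{Conclusion}\label{end}

\begin{proof}[Proof of theorem \ref{bounded}]
Since $\chi(\Sigma)=0$, the manifold $\Sigma\cs\Pi_2$ has as many summands $\Pi_j$ with $j$ even as with $j$ odd. Pair them off. Each pair is either some $A_r$, or $\Pi_r\cs\Pi_{r+2\ell-1}$ for some type $(r,\ell)$.

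Let $n\geq5$. By \eqref{growth} and lemma \ref{split}, we can choose the integers $k$ so that $X_1$ contains the required number of pairs of each type, with an excess of $O(1)$. For $n\leq4$, take $X_1=\Pi_3$ as in lemma \ref{seed}. Then apply theorem \ref{surgery} once for each $r$, to add the required number of copies of $A_r$, or one more.

The result is a simply connected complex manifold $X'\cs\Sigma$ with $b(X')=O(1)$. It contains a tube. Its Euler characteristic is zero, because $\chi(X_1)=0$ and the surgeries do not change $\chi$.
\end{proof}

\begin{Cor}\label{betti}
There is a constant $C'(n)$ with the following property. Let $b_0,\dots,b_{2n}$ be integers with $b_0=1$, $b_1=0$, $b_j=b_{2n-j}$, $\sum(-1)^jb_j=0$, and $b_j\geq C'(n)$ for $2\leq j\leq n$. Then they are the Betti numbers of a simply connected compact complex manifold of dimension $n$.
\end{Cor}

\begin{proof}
The conditions force $b_n$ to be even, so the $b_j$ are the Betti numbers of a sum of products $\Sigma$. Fix an integer $m$ which is large in terms of $n$ and $C(n)$. If $C'(n)\geq2m$, we can write
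$$\Sigma=\Sigma_1\cs m(A_2\cs\cdots\cs A_{n-1}),\qquad\chi(\Sigma_1)=0.$$
Let $X=X'\cs\Sigma_1$ be given by theorem \ref{bounded}. The difference between the Betti numbers of $\Sigma$ and those of $X$ corresponds to an element $\sum m_jA_j$, with $m_j=m+O(1)$ uniformly in $m$.

If $n$ is even and $m_{n-1}$ is odd, blow up $X$ along the core of a small tube. This adds $(1+t)^2(t^2+t^4+\dots+t^{2n-4})$ to the Poincar\'e polynomial. So it increases $b_n$ by $2$, and changes the parity of $m_{n-1}$. The other $m_j$ change by $O(1)$, and the manifold is still simply connected with a tube.

Lemma \ref{count} now applies. The corresponding surgeries of theorem \ref{surgery} produce the required Betti numbers.
\end{proof}

\begin{thebibliography}{GTY}
\bibitem[Ba]{Ba} L. Battisti, \emph{LVMB manifolds and quotients of toric varieties}, Math. Z. 275 (2013); arXiv:1206.7073.
\bibitem[Bo]{Bo} F. Bosio, \emph{Vari\'et\'es complexes compactes: une g\'en\'eralisation de la construction de Meersseman et L\'opez de Medrano--Verjovsky}, Ann. Inst. Fourier 51 (2001).
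\bibitem[BM]{BM} F. Bosio and L. Meersseman, \emph{Real quadrics in $\C^n$, complex manifolds and convex polytopes}, Acta Math. 197 (2006).
\bibitem[BV]{BV} E. Brieskorn and A. Van de Ven, \emph{Some complex structures on products of homotopy spheres}, Topology 7 (1968).
\bibitem[CE]{CE} E. Calabi and B. Eckmann, \emph{A class of compact, complex manifolds which are not algebraic}, Ann. of Math. 58 (1953).
\bibitem[En]{En} P. Engel, \emph{Complex structures on $S^6$}, arXiv:2609.38442.
\bibitem[Fr]{Fr} R. Friedman, \emph{On threefolds with trivial canonical bundle}, Proc. Sympos. Pure Math. 53 (1991).
\bibitem[GTY]{GTY} M. Gao, Z. Tang and W. Yan, \emph{Complex structures on products with $S^4$}, arXiv:2611.29987.
\bibitem[GL]{GL} S. Gitler and S. L\'opez de Medrano, \emph{Intersections of quadrics, moment-angle manifolds and connected sums}, Geom. Topol. 17 (2013).
\bibitem[GGP]{GGP} D. Grantcharov, G. Grantcharov and Y. S. Poon, \emph{Calabi--Yau connections with torsion on toric bundles}, J. Differential Geom. 78 (2008).
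\bibitem[LV]{LV} S. L\'opez de Medrano and A. Verjovsky, \emph{A new family of complex, compact, non-symplectic manifolds}, Bol. Soc. Brasil. Mat. 28 (1997).
\bibitem[LT]{LT} P. Lu and G. Tian, \emph{The complex structures on connected sums of $S^3\times S^3$}, in Manifolds and geometry (Pisa, 1993), Cambridge Univ. Press, 1996.
\bibitem[Me]{Me} L. Meersseman, \emph{A new geometric construction of compact complex manifolds in any dimension}, Math. Ann. 317 (2000).
\bibitem[Mi1]{Mi1} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, 1968.
\bibitem[Mi2]{Mi2} J. Milnor, \emph{On the 3-dimensional Brieskorn manifolds $M(p,q,r)$}, in Ann. of Math. Studies 84, 1975.
\bibitem[Ni]{Ni} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).
\bibitem[Sm]{Sm} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962).
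\bibitem[St]{St} J. Stelzig, \emph{Differential forms and invariants of complex manifolds}, arXiv:2503.05983.
\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology 5 (1966).
\bibitem[Ya]{Ya} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1 (1993).
\end{thebibliography}

\end{document}
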